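\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cT{\mathcal{T}}
\newcommand\cW{\mathcal{W}}
\def\bC{\mathbf{C}}
\def\bQ{\mathbf{Q}}
\def\bR{\mathbf{R}}
\def\bZ{\mathbf{Z}}
\def\CP{\mathbf{CP}}
\DeclareMathOperator{\ph}{ph}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Families of nearby Lagrangians of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cL(M)$ be the space of closed connected exact Lagrangian submanifolds of $T^*M$. We show that the strong nearby Lagrangian conjecture fails rationally: the homotopy groups of $\cL(M)$ can contain elements of infinite order, already for $M=S^1\times S^6$. If $M$ is orientable and contains a rationally essential sphere of dimension at least $11$ and positive codimension with trivial normal bundle, this happens in infinitely many explicit degrees. The stable theory of tubes, which underlies the recent counterexample to the nearby Lagrangian conjecture, cannot detect elements of infinite order. We detect them with a refinement of the tube torsion of \'Alvarez-Gavela, Igusa and Sullivan, which takes values in real cohomology rather than in cosets of the Pontryagin character.
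\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $M$ be a closed connected manifold of dimension $n$. A \emph{nearby Lagrangian} is a closed connected exact Lagrangian submanifold of $T^*M$. We write $\cL(M)$ for the space of nearby Lagrangians, with the $C^\infty$ topology and with the zero section as basepoint. The nearby Lagrangian conjecture predicted that $\cL(M)$ is connected, and its strong form that $\cL(M)$ is contractible. The local version of the strong form is true in dimension two, by Eliashberg and Polterovich \cite{EP96}.

In high dimensions the main tool has been Waldhausen's stable space of tubes $\cT_\infty$ \cite{W82}. Following work of Kragh \cite{Kra18}, Abouzaid, Courte, Guillermou and Kragh \cite{ACGK} attached to each nearby Lagrangian a map from $M$ to the homotopy quotient $\cT_\infty/BO$ of tubes by rigid tubes. This map constrains the normal invariant \cite{AACK} and the parametrized Whitehead torsion \cite{CP25}. \'Alvarez-Gavela, Igusa and Sullivan \cite{AIS} extracted from tubes a higher torsion invariant in $H^*(M;\bR)$, defined modulo the image of a normalized Pontryagin character, and asked whether it can be nontrivial for a nearby Lagrangian. The conjecture itself was then disproved in \cite{OAI} for $M=S^9\times S^{N-1}$ with $N$ sufficiently large and even. The obstruction there is a $2$-torsion class of tubes, which higher torsion does not see.

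All of these invariants have finite order. Indeed, the rigid tube map $BO\to\cT_\infty$ is a rational equivalence by a theorem of B\"okstedt \cite{B82}, so the homotopy groups of $\mathrm{Map}(M,\cT_\infty/BO)$ are torsion. This leaves room for two repairs of the strong conjecture: $\cL(M)$ might be rationally contractible, and more precisely it might have the homotopy type of this mapping space. We show that both are false, and that higher torsion is the reason.

\begin{theorem}\label{thm:A}
Let $M=S^a\times X$, where $a\geq 6$ and $X$ is a closed connected manifold with $b_1(X)>0$. Then $\pi_j\cL(M)$ contains an element of infinite order for some odd $j\leq 2n+3$. For $M=S^6\times S^1$ this holds for some odd $j\leq 15$.
\end{theorem}

The Lagrangians in the proof are explicit. They are built from the orbits of the circle acting on $\bC^3$ with weights $1,2,3$. With a larger sphere, and with a theorem of Krannich and Randal-Williams \cite{KRW} as additional input, we can locate classes of infinite order exactly and drop the symmetry of $M$.

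\begin{theorem}\label{thm:B}
Suppose that $M$ contains an open subset diffeomorphic to $S^a\times Q$, where $a\geq 11$ and $Q$ is the interior of a compact connected manifold with nonempty boundary. Let $\beta_i$ be the rank of the composition
$$H^i_c(Q;\bQ)\to H^i_c(S^a\times Q;\bQ)\to H^i(M;\bQ).$$
Then for every $j\geq 2$
$$\dim_\bQ\ \pi_j\cL(M)\otimes\bQ\ \geq\ \sum_{4k>2n}\beta_{4k-j}.$$
\end{theorem}

\begin{example}
If $M$ is orientable and contains an embedded sphere $S^a$, $11\leq a<n$, with trivial normal bundle and nonzero in $H_a(M;\bQ)$, take $Q=\bR^{n-a}$. Then $\pi_{4k-n+a}\cL(M)$ has positive rank whenever $4k>2n$. If $M=S^a\times X$ with $X$ closed, connected and of positive dimension, take $Q$ to be the complement of a point in $X$. Then $\beta_i=b_i(X)$ for all $i\geq1$. In particular $\pi_j\cL(S^{11}\times T^4)$ has positive rank for every $j\geq 28$.
\end{example}

The invariant behind both theorems removes the indeterminacy of tube torsion. That indeterminacy comes from adding a family of quadratic forms to a generating function, which also changes the induced stable nullhomotopy of the Gauss map. But the Gauss map of a family of $n$-dimensional Lagrangians has rank $n$, however many parameters there are. Its characteristic classes of high degree therefore vanish for a second, unstable reason. Comparing the two reasons gives a secondary class with exactly the same indeterminacy as the torsion, and the difference of the two is unambiguous.

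We allow the base to vary in a fiber bundle $M\to Y\to B$. Families and their generating functions are defined in Section \ref{sec:families}.

\begin{theorem}\label{thm:C}
Let $F$ be a generating function for a family of nearby Lagrangians over $B$. For each even $r>n$ there is a class $\nu_r(F)\in H^{2r}(Y;\bR)$ with the following properties.
\begin{enumerate}
\item It is unchanged by homotopies of $F$ through generating functions of families.
\item It is unchanged by twisted stabilization of $F$.
\item It vanishes if the family is homotopic to the family of zero sections.
\end{enumerate}
\end{theorem}

\begin{remark}
For a single Lagrangian the classes $\nu_r$ vanish for degree reasons. So we do not decide the question of \cite{AIS} in its original form, and we prove nothing about $\pi_0\cL(M)$. What we show is that in families higher torsion is a nontrivial invariant of nearby Lagrangians.
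\end{remark}

\begin{remark}
The idea of turning a family of tubes into an embedded Lagrangian over a product with a sphere, by separating the momenta of its sheets, is taken from \cite{OAI}. We prove the version we need in Section \ref{sec:tubes}. The relation between generating forms and nullhomotopies of the Gauss map is due to Giroux \cite{G90}, and relative characteristic classes to Kervaire \cite{Ker57}. Our secondary class is modelled on the way Weiss \cite{We21} plays topological Pontryagin classes against the vanishing forced by the rank of a vector bundle.
\end{remark}

\subsection{Structure of the article}

In Section \ref{sec:torsion} we define $\nu_r$ and prove Theorem \ref{thm:C}. In Section \ref{sec:tubes} we construct families of nearby Lagrangians from tubes and compute their invariants. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:examples}. Cohomology has real coefficients unless stated otherwise.

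\section{Torsion of families of nearby Lagrangians}\label{sec:torsion}

\subsection{Families and generating functions}\label{sec:families}

Let $Y\to B$ be a smooth bundle of closed manifolds with fibers $M_b\cong M$ and vertical tangent bundle $T$. A \emph{family} is a smooth family of nearby Lagrangians $L_b\subset T^*M_b$, $b\in B$. Weinstein neighborhoods give charts on $\cL(M)$ modelled on spaces of exact $1$-forms, so continuous families and homotopies can be smoothed.

We use the terminology of \cite{AIS}. A function $g:\bR^N\to\bR$ is of \emph{quadratic tube type} if it is $2$-homogeneous, is smooth and without critical points away from the origin, and is homotopic through such functions to a nondegenerate quadratic form. Its \emph{index} is the index of that form, and its \emph{tube} is $\{g\leq0\}\cap S^{N-1}$. A smooth function is of \emph{tube type} if its gradient differs by a bounded amount from the gradient of such a $g$. It is then assigned the tube of $g$.

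A fibered function of tube type $F:Y\times\bR^N\to\bR$ thus has a tube bundle over $Y$. Throughout we assume that the index is even and that the tube bundle is orientable, that is, $\pi_1Y$ acts trivially on the homology of the tube. We make $N$ a multiple of four by adding positive squares. A \emph{twisted stabilization} of $F$ is a sum $F\oplus q$, where $q$ is a family of nondegenerate quadratic forms over $Y$ whose negative eigenbundle is orientable of even rank.

\begin{definition}
A fibered function of tube type $F(x,w)$ is a \emph{generating function} for the family $L_b$ if, for each $b$, the restriction of $\partial_wF$ to $M_b\times\bR^N$ is transverse to zero and $(x,w)\mapsto(x,\partial_xF)$ embeds its zero set onto $L_b$.
\end{definition}

Write $\Sigma_F=\{\partial_wF=0\}\subset Y\times\bR^N$. The projection $\Sigma_F\to Y$ is a homotopy equivalence, because each $L_b\to M_b$ is one \cite{A12,Kra13}. We use it to identify their cohomology.

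Let $\tau_{2k}\in H^{4k}(Y)$ be the higher torsion classes \cite{I02} of the tube bundle of $F$. It is convenient to rescale them. Define $t(F)=(t_\rho(F))_{\rho\geq0}$ with $t_\rho(F)\in H^{2\rho}(Y)$ by
$$-\tau_{2k}=\tfrac12(-1)^k\zeta(2k+1)\,t_{2k}(F)\qquad(k\geq1),$$
and $t_\rho(F)=0$ if $\rho$ is odd or zero. Likewise, for a real vector bundle $E$ put $\ph_\rho(E)=ch_\rho(E\otimes\bC)$ for $\rho>0$ and $\ph_0(E)=0$. The following facts are in \cite[Section 3]{AIS}. The last two are instances of Igusa's framing principle.

\begin{proposition}\label{prop:t}
\begin{enumerate}
\item The class $t(F)$ depends only on the tube bundle up to fiberwise isotopy, and it commutes with pullback.
\item If $q$ has negative eigenbundle $E$, then $t(F\oplus q)=t(F)+\ph(E)$.
\item If $F$ has exactly one critical point in each fiber, nondegenerate and with negative eigenbundle $E$, then $t(F)=\ph(E)$.
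\end{enumerate}
\end{proposition}

By (1) we may also write $t(g)$ for a fibered function $g$ of quadratic tube type. We will use functions defined on a Euclidean vector bundle $V\to Y$ as well. By convention these are replaced with their sum with $|u|^2$ on a complement of $V$ in a trivial bundle.

\begin{lemma}\label{lem:lift}
Let $F$ generate the family $L_{b,0}$ and let $L_{b,s}$, $s\in[0,1]$, be a homotopy of families. Then $L_{b,s}$ has a smooth path of generating functions $F_s$, where $F_0$ is the sum of $F$ and a constant nondegenerate quadratic form of even index.
\end{lemma}

\begin{proof}
Choose primitives $z_{b,s}$ of the Liouville form on $L_{b,s}$, smooth in $(b,s)$ and given by the values of $F$ when $s=0$. For each $s$ the resulting Legendrians in $J^1M_b$ are the reductions of a unique Legendrian $\Lambda_s\subset J^1Y$ which submerses onto $B$. In a local trivialization of $Y$, its momentum along $B$ is $\partial_bz-p\,\partial_bq$. Each $\Lambda_s$ is embedded, and $\Lambda_0$ is generated by $F$.

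The homotopy lifting property for generating functions of tube type (\cite[Section 3]{AIS}, \cite[Theorem 4.1.1]{EG98}) gives functions $F_s$ of the required form which generate $\Lambda_s$. Since $\Sigma_{F_s}\cong\Lambda_s\to B$ is a submersion, the transversality condition holds over each $M_b$, and $F_s$ generates $L_{b,s}$ there.
\end{proof}

\subsection{A secondary class of Hessians}

Let $Z$ be a compact manifold and $T\to Z$ a Euclidean vector bundle of rank $n$. Put $A=T\oplus\bR$ and $A_\bC=A\otimes\bC$. The extra line will be needed in Section \ref{sec:tubes}.

\begin{definition}
A \emph{Hessian pair} $(C,D)$ over $Z$ consists of a bundle map $C:A\to\bR^N$ and a family $D$ of symmetric $N\times N$ matrices, such that the images of $C$ and $D$ span $\bR^N$ at every point.
\end{definition}

The matrix $D+iCC^*$ is invertible. Indeed, if it kills $w$, then the imaginary part of $\langle(D+iCC^*)w,w\rangle$ shows that $C^*w=0$. Then also $Dw=0$, so $w=0$. With $R=(D+iCC^*)^{-1}$ we define
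$$U(C,D)=1-2i\,C^*RC.$$
The identity $R^*-R=2iR^*CC^*R$ shows that this is a unitary automorphism of $A_\bC$. It plays the role of the Gauss map.

It has a canonical stable nullhomotopy. For $s\in[0,1]$ set
$$C_s=\big((1-s)C,\ s(1-s)I\big):A\oplus\bR^N\to\bR^N,\qquad D_s=(1-s)D+sI.$$
The images of $C_s$ and $D_s$ span for all $s$, because $C_s$ is onto for $0<s<1$ and $D_1=I$. So $u_s=U(C_s,D_s)$ is a path of automorphisms of $A_\bC\oplus\bC^N$ from $U(C,D)\oplus1$ to the identity.

Clutching along a circle with $u_s$ gives a vector bundle on $Z\times[0,1]\times S^1$. Since $u_1=1$, it descends to a bundle $\cW$ on $Z\times D^2$, where $D^2$ is obtained by collapsing $\{1\}\times S^1$. Over $Z\times\partial D^2$ the bundle $\cW$ is the sum of a bundle of rank $n+1$ and the trivial bundle $\bC^N$. Hence it is classified by a map of pairs
$$(Z\times D^2,Z\times\partial D^2)\to\big(BU(n+1+N),BU(n+1)\big).$$
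The cohomology of the pair on the right is the ideal generated by the Chern classes $c_{r+1}$ with $r>n$.

\begin{definition}
For even $r>n$, let $m_r(C,D)\in H^{2r}(Z)$ be the pullback of the relative class $c_{r+1}$, integrated over $D^2$.
\end{definition}

This class is natural and invariant under homotopies of Hessian pairs. For a sequence $t=(t_\rho)$ of classes $t_\rho\in H^{2\rho}$ we write
$$\chi_r(t)=\sum_{i=0}^r\,(r-i)!\ c_i(T\otimes\bC)\ t_{r-i}.$$

\begin{lemma}\label{lem:m}
Let $D'$ be a family of invertible symmetric $N'\times N'$ matrices with negative eigenbundle $E$. With a suitable universal orientation of $D^2$,
$$m_r(C,D\oplus D')=m_r(C,D)+\chi_r(\ph(E)).$$
In particular, if $D$ is invertible with negative eigenbundle $E$, then $m_r(C,D)=\chi_r(\ph(E))$.
\end{lemma}

\begin{proof}
We may deform $D'$ to be $-1$ on $E$ and $+1$ on $E^\perp$. The path $u_s$ for $(C,D\oplus D')$ is the sum of the path for $(C,D)$ and the loop
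$$(D'_s-i\epsilon_s^2)(D'_s+i\epsilon_s^2)^{-1},\qquad\epsilon_s=s(1-s).$$
This loop is scalar on each of $E_\bC$ and $E^\perp_\bC$. It has degree $\pm1$ on the first and degree $0$ on the second. So $\cW$ changes by adding the bundle $\cW'=(E_\bC\otimes H)\oplus E_\bC^\perp$ on $Z\times(D^2/\partial D^2)$, where $H$ is a line bundle on $S^2$ whose Chern class $\sigma$ is a generator. We orient $D^2$ by $\sigma$. If $x_l$ are the Chern roots of $E_\bC$, then
$$c(\cW')=\prod_l\frac{1+x_l+\sigma}{1+x_l}=1+\sigma\sum_l\frac1{1+x_l}=1+\sigma\sum_{\rho\geq0}(-1)^\rho\rho!\,ch_\rho(E_\bC).$$
The odd $ch_\rho(E_\bC)$ vanish. The absolute Chern classes of $\cW$ are those of $T\otimes\bC$. The Whitney formula now gives the first claim, the term with $\rho=0$ being zero because $c_r(T\otimes\bC)=0$.

For the second claim, shrink $C$ to zero and apply the first claim to the pair with $N=0$, for which $m_r=0$.
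\end{proof}

\subsection{The invariant}

Let $F$ be a generating function for a family. Along $\Sigma_F$ put $D=\partial_w^2F$, and let $C$ be the derivative of $\partial_wF$ along the fibers $M_b$, extended by zero on the extra line of $A$. The transversality condition says exactly that $(C,D)$ is a Hessian pair over $\Sigma_F$. Write $m_r(F)=m_r(C,D)$.

\begin{definition}
For even $r>n$, the \emph{real torsion} of $F$ is
$$\nu_r(F)=\chi_r(t(F))-m_r(F)\ \in H^{2r}(Y).$$
\end{definition}

When the real Pontryagin classes of $T$ vanish, the first term is a nonzero multiple of the tube torsion class of degree $2r$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
In a homotopy $F_s$ the manifolds $\Sigma_{F_s}$ form a bundle over $[0,1]$, so $m_r(F_s)$ is constant. So is $t(F_s)$, by Proposition \ref{prop:t}(1). This proves (1).

A twisted stabilization with negative eigenbundle $E$ adds $\chi_r(\ph(E))$ to both terms of $\nu_r$, by Proposition \ref{prop:t}(2) and Lemma \ref{lem:m}. This proves (2).

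For (3), Lemma \ref{lem:lift} together with (1) and (2) reduces us to the case where $F$ generates the family of zero sections. Then $\Sigma_F\to Y$ is a diffeomorphism, so $F$ has exactly one critical point in each fiber and it is nondegenerate. If $E$ is its negative eigenbundle, both terms of $\nu_r(F)$ equal $\chi_r(\ph(E))$, by Proposition \ref{prop:t}(3) and Lemma \ref{lem:m}.
\end{proof}

\section{From tubes to nearby Lagrangians}\label{sec:tubes}

Fix a bundle $M\to Y\to B$ together with the following data:
\begin{itemize}
\item a Euclidean vector bundle $V\to B$ of rank $a+1$, and a fiberwise open embedding $S(V)\times Q\subset Y$, where $Q$ is a connected noncompact manifold;
\item a fiberwise nondegenerate quadratic form $g^0$ on $V$, whose negative eigenbundle $E^0$ is orientable of even rank;
\item a smooth family $g_{b,y}:V_b\to\bR$ of functions of quadratic tube type, for $b\in B$ and $y\in Q$, which equals $g^0_b$ for $y$ outside a compact set $Q_0\subset Q$.
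\end{itemize}
We regard $g$ as a fibered function over $Y$, independent of the point of $S(V)$ and extended by $g^0$. Its tube bundle is orientable in all our applications, and we assume this.

\begin{proposition}\label{prop:construct}
These data determine, up to homotopy, a family of nearby Lagrangians $L_b$ with a generating function $F$ such that
$$\nu_r(F)=\chi_r\big(t(g)-\ph(E^0)\big)\qquad\text{for all even }r>n.$$
If $g_{b,y}=g^0_b$ for all $y$, then $L_b$ is the zero section. The construction is compatible with homotopies and concatenations of the data.
\end{proposition}

\begin{proof}
\emph{The function.} Since $Q$ is connected and noncompact, it has a function with no critical points on $Q_0$. Let $\lambda:Y\to\bR$ agree with this function near $S(V)\times Q_0$. Let $v$ be a section of the pullback of $V$ to $Y$ which is the tautological unit section near $S(V)\times Q_0$. Define $w^0$ by $\nabla g^0(w^0)=v$.

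To remove the singularity of $g$ at the origin, put $\tilde g=g^0+\kappa(|w|/\epsilon)(g-g^0)$, where the smooth function $\kappa$ is $0$ near $0$ and $1$ on $[1,\infty)$. On $\{|w|\leq\epsilon\}$ the gradients of $g$ and $\tilde g$ are $O(\epsilon)$, and we choose $\epsilon$ so that they have norm less than $1$ there. For a large constant $K$ set
$$F=e^{K\lambda}\big(\tilde g(w)-\langle v,w\rangle+g^0(w^0)\big).$$
This is a fibered function of tube type with the same tube bundle as $g$. Wherever $g=g^0$ it equals $e^{K\lambda}g^0(w-w^0)$, so it generates the zero section. It remains to examine $F$ over $S(V_b)\times Q_0$ for fixed $b$. The last term of $F$ only translates the Lagrangian by the differential of a function on the base, so we ignore it.

\emph{Transversality.} The critical points are the solutions of $\nabla g(w)=v$. For each $y$ they form the star-shaped sphere $\{|\nabla g_{b,y}|=1\}$. By homogeneity, at such a point
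$$\langle v,w\rangle=2g(w),\qquad \mathrm{Hess}\,g(w)\,w=v.$$
Varying $v$ in the unit sphere changes $\nabla g(w)-v$ in all directions of $v^\perp$, and varying $w$ radially changes it in the direction $v$. So $\partial_wF$ is transverse to zero, and $F$ generates an exact Lagrangian immersion of a closed connected manifold.

\emph{Embeddedness.} At a critical point, the momentum along the sphere is the projection of $-e^{K\lambda}w$ to $v^\perp$. The momentum along $Q$ is
$$e^{K\lambda}\big(\partial_yg(w)-Kg(w)\,d\lambda\big).$$
Suppose that two critical points $w,w'$ over the same $(v,y)$ have the same momenta. The first formula gives $w-w'=cv$ for some $c\in\bR$. Pairing with $v$ gives $g(w)-g(w')=c/2$. The second formula then gives
$$\tfrac12K|c|\,|d\lambda|=|\partial_yg(w)-\partial_yg(w')|\leq C_0|w-w'|=C_0|c|.$$
Here $C_0$ is a Lipschitz constant for $\partial_yg$ on a ball containing all the critical points. It exists because $\partial_yg$ is $C^1$ in $w$, and by compactness it can be chosen independent of $b$, $y$ and $K$. If $K\min_{Q_0}|d\lambda|>2C_0$, it follows that $c=0$. So every $L_b$ is embedded.

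The same $K$ works for all members of a compact set of data, and any larger $K$ works too. With $\lambda$ and $v$ fixed, this gives the last assertion.

\emph{The invariant.} We have $t(F)=t(g)$. Let $(C,D)$ be the Hessian pair of $F$, and deform it in three steps. First, change the value of $C$ on the unit vector of the extra line from $0$ to $v$. Over $S(V)\times Q_0$ the map $C$ is now onto $V$, since its image already contained $v^\perp$. Second, move $D$ linearly to $e^{K\lambda}\mathrm{Hess}\,g^0$. This is a path of Hessian pairs, because outside $S(V)\times Q_0$ these two matrices are already equal. Third, shrink $C$ to zero. On the complement of $V$ the matrix $D$ stays positive definite throughout. Lemma \ref{lem:m} now gives $m_r(F)=\chi_r(\ph(E^0))$.
\end{proof}

\section{Families with nontrivial torsion}\label{sec:examples}

\subsection{Tubes around circle orbits}

Let $G=S^1$, let $\bC_m$ be the representation of weight $m$, and for $a\geq6$ consider
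$$\bR^{a+1}=\bC_1\oplus\bC_2\oplus\bC_3\oplus\bR^{a-5}.$$
Let $\Omega\subset S^a$ be the set of points with trivial stabilizer. Its complement is the union of the unit spheres of $\bC_2\oplus\bR^{a-5}$ and $\bC_3\oplus\bR^{a-5}$, which have codimension $4$. So $\Omega$ is $2$-connected, and $\pi_2(\Omega/G)\cong\pi_1G=\bZ$.

Represent a generator by a smooth family of free orbits $O_\sigma$, $\sigma\in S^2$, equal to the unit circle of $\bC_1$ near the basepoint. These orbits form a principal circle bundle over $S^2$ whose Euler class generates $H^2(S^2;\bZ)$.

Let $d_\sigma$ be the spherical distance to $O_\sigma$ and let $\delta>0$ be small. Choose smooth $G$-invariant functions $g_\sigma$ on $S^a$, depending smoothly on $\sigma$, with
$$g_\sigma=\sin^2d_\sigma-\tan^2\delta\,\cos^2d_\sigma\quad\text{where }d_\sigma\leq2\delta,$$
and $g_\sigma>0$ elsewhere. Extend them $2$-homogeneously. These conditions are convex. For $\sigma$ near the basepoint they are satisfied by the quadratic form
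$$g^0(z_1,w')=|w'|^2-\tan^2\delta\,|z_1|^2,\qquad z_1\in\bC_1,\quad w'\in\bC_1^\perp,$$
and we take $g_\sigma=g^0$ there. Zero is a regular value of $g_\sigma$ on $S^a$, so by Euler's identity $g_\sigma$ has no critical points away from the origin. As $S^2$ is connected, each $g_\sigma$ is of quadratic tube type and has index $2$.

Fix an even $r>n$. Let $V=S^{2r-1}\times_G\bR^{a+1}$ be the associated bundle over $\CP^{r-1}$. If $\ell$ is the line bundle associated to $\bC_1$ and $x=c_1(\ell)$, then
$$V=\ell\oplus\ell^2\oplus\ell^3\oplus\bR^{a-5}.$$
The invariant functions $g^0$ and $g_\sigma$ define fibered functions on $V$, and $E^0=\ell$.

\begin{lemma}\label{lem:orbit}
For a suitable generator $s$ of $H^2(S^2;\bZ)$, the fibered function $g=(g_\sigma)$ over $\CP^{r-1}\times S^2$ satisfies
$$\rho!\,\big(t_\rho(g)-\ph_\rho(E^0)\big)=2\rho\,s\,x^{\rho-1}\qquad\text{for all even }\rho\geq2.$$
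\end{lemma}

\begin{proof}
The orbits $O_\sigma$ form the unit circle bundle of a complex line bundle $\xi$ over $\CP^{r-1}\times S^2$. Restricting to the two factors shows that $c_1(\xi)=x+s$.

Add a positive form $|u|^2$ on a complement of $V$ of very large rank. On the unit sphere, a critical point of $g(w)+|u|^2$ with nonpositive value has $u=0$, and hence lies on the orbit, which is a Morse--Bott minimum. So the tube bundle is a fiberwise tubular neighborhood of a copy of $S(\xi)$ in a trivial bundle of high-dimensional spheres. By general position this copy is fiberwise isotopic to a linearly embedded one. By uniqueness of tubular neighborhoods, the tube bundle is then isotopic to that of a family of quadratic forms with negative eigenbundle $\xi$. Proposition \ref{prop:t} gives $t(g)=\ph(\xi)$.

For even $\rho\geq2$ we have $\rho!\ph_\rho(\xi)=2(x+s)^\rho$ and $\rho!\ph_\rho(\ell)=2x^\rho$. Since $s^2=0$, the lemma follows.
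\end{proof}

Thus these tubes are stably rigid, and their tube torsion is trivial modulo the Pontryagin character. It is the rank of the Gauss map that makes them visible.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $r$ be the least even integer greater than $n$, so that $8\leq r\leq n+2$. Since $b_1(X)>0$, there is a connected, cooriented, nonseparating closed hypersurface $Z\subset X$. Let $Q=Z\times\bR$ be a tubular neighborhood, and let $\gamma\subset X$ be an embedded circle which meets $Q$ in a single fiber $\bR$.

Choose a smooth map $\varphi:S^1\times\bR\to S^2$ of degree one which is equal to the basepoint outside a small disk missing $\{1\}\times\bR$. For $\theta\in S^1$ and $y=(z,h)\in Q$ put $g_{\theta,y}=g_{\varphi(\theta,h)}$. We apply Proposition \ref{prop:construct} with
$$B=\CP^{r-1}\times S^1,\qquad Y=S(V)\times X\times S^1,$$
where the last factor is the parameter $\theta$. We take $v$ to be the tautological section and pull $\lambda$ back from $X$.

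Let $\Gamma$ be the space of sections of the bundle over $\CP^{r-1}$ whose fiber over $b$ is $\cL(S(V_b)\times X)\cong\cL(M)$. It is based at the family of zero sections, and our family is a based loop $\alpha$ in $\Gamma$. For $e\geq1$ the loop $\alpha^e$ is the family obtained by concatenating $e$ copies of $\varphi$. Let $F_e$ be its generating function.

The action of $G$ on $S^a$ has a fixed point, so $S(V)\to\CP^{r-1}$ has a section. Together with $\gamma$ it gives a map from $\CP^{r-1}\times\gamma\times S^1$ to $Y$, along which we evaluate $\nu_r(F_e)$. There
$$c(T\otimes\bC)=(1-x^2)(1-4x^2)(1-9x^2)=1-14x^2+49x^4-36x^6,$$
and the class $s$ pulls back to $e$ times a generator $s'$ of $H^2(\gamma\times S^1;\bZ)$. By Proposition \ref{prop:construct} and Lemma \ref{lem:orbit}, the class $\nu_r(F_e)$ pulls back to
$$2e\,s'x^{r-1}\big[\,r-14(r-2)+49(r-4)-36(r-6)\,\big]=96\,e\,s'x^{r-1}\neq0.$$
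By Theorem \ref{thm:C}(3), $\alpha^e$ is not nullhomotopic. So $\alpha$ has infinite order in $\pi_1\Gamma$.

Restricting sections from $\CP^i$ to $\CP^{i-1}$ is a fibration with fiber $\Omega^{2i}\cL(M)$. Hence $\pi_1\Gamma$ has a finite normal series whose quotients are subquotients of $\pi_{2i+1}\cL(M)$, for $0\leq i\leq r-1$. An extension of torsion groups is a torsion group, so one of these homotopy groups contains an element of infinite order. Its degree is odd and at most $2r-1\leq2n+3$. If $n=7$, then $r=8$ and the degree is at most $15$.
\end{proof}

\begin{remark}
The same computation applies to $M=S^6\times S^2$, with $Q$ the complement of the basepoint in $S^2$, $g_y=g_\sigma$ for $y=\sigma$, and $B=\CP^9$. It gives an explicit $S^1$-invariant nearby Lagrangian in $T^*(S^6\times S^2)$ which is not isotopic to the zero section through invariant nearby Lagrangians.
\end{remark}

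\subsection{Tubes from h-cobordisms}

Let $H(D^d)$ be the space of h-cobordisms on $D^d$, and $\cH_\infty$ its stabilization. We use three known results.
\begin{enumerate}
\item For every $k\geq1$ the higher torsion $\tau_{2k}$ is nonzero on $\pi_{4k}\cH_\infty$. This is Igusa's computation for Hatcher's example \cite[Chapter 6]{I02}.
\item For $d\geq10$ the map $H(D^d)\to\cH_\infty$ is surjective on rational homotopy groups in all degrees \cite{KRW}.
\item A bundle of h-cobordisms on $D^d$ can be stacked on the boundary of a standard tube in $S^{d+1}$ \cite{W82}. Up to a sign depending on conventions, the resulting tube bundle has the same higher torsion \cite[Section 3]{AIS}.
\end{enumerate}

Fix $a\geq11$ and a nondegenerate quadratic form $g^0$ of index $2$ on $\bR^{a+1}$. Let $\cT^q$ be the space of functions of quadratic tube type on $\bR^{a+1}$, based at $g^0$. The defining functions of a given tube form a convex set. So (1)--(3) with $d=a-1$ provide, for every $k\geq1$, a based map
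$$\theta_k:S^{4k}\to\cT^q\qquad\text{with}\qquad t_{2k}(\theta_k)\neq0\in H^{4k}(S^{4k}).$$
The point of (2) is that $a$ does not depend on $k$. We need $4k>2n>2a$, which is beyond the stable range of $D^{a-1}$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $Q^+$ be the one-point compactification of $Q$, which has the homotopy type of a finite complex of dimension at most $n$. Let $\Pi$ be the abelian group of based homotopy classes of maps $S^j\wedge Q^+\to\cT^q$. Each class is represented by a smooth family $g_{b,y}$ which equals $g^0$ for $b$ near the basepoint and for $y$ outside a compact set. Proposition \ref{prop:construct}, with $Y=S^j\times M$ and $V$ trivial, defines a homomorphism
$$\Phi:\Pi\to\pi_j\cL(M).$$
The torsion $g\mapsto t(g)\in H^j(S^j)\otimes H^*(M)$ is also a homomorphism on $\Pi$, by naturality.

Let $4k>2n$ and $i=4k-j$. If $\beta_i\neq0$ then $i\geq1$, so
$$\dim(S^j\wedge Q^+)\leq 4k-1+n\leq8k-2.$$
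In this range, by Serre's theorem on cohomotopy \cite{S53}, every class in $H^{4k}(S^j\wedge Q^+;\bQ)\cong H^i_c(Q;\bQ)$ has a nonzero multiple which is pulled back from the generator by a map to $S^{4k}$. Compose such maps with $\theta_k$. We obtain $\beta_i$ elements of $\Pi$ whose torsion classes are linearly independent and lie in $H^j(S^j)\otimes H^i(M)$, in total degree $4k$. Letting $k$ vary, we get $\sum_{4k>2n}\beta_{4k-j}$ elements with linearly independent torsion.

Let $g$ be a nontrivial integral combination of these elements, with generating function $F$. Then $t(g)\neq0$, while $t_\rho(g)=0$ for $\rho\leq n$. Let $r$ be minimal with $t_r(g)\neq0$. It is even and greater than $n$. Since $E^0$ is trivial, Proposition \ref{prop:construct} gives
$$\nu_r(F)=\chi_r(t(g))=r!\,t_r(g)\neq0.$$
By Theorem \ref{thm:C}(3), $\Phi(g)\neq0$. So the images of our elements in $\pi_j\cL(M)$ are linearly independent.
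\end{proof}

\subsection{What remains open}

The torsion of every family constructed here is constant along a sphere in $M$, of positive codimension. If that sphere lies in a ball, the torsion is zero. So the method does not reach spheres, tori or local Lagrangian knots.

\begin{question}
Does $\cL(S^n)$ have a homotopy group of positive rank for large $n$? Is $\cL(M)$ rationally contractible for every closed $3$-manifold $M$?
\end{question}

\end{document}
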